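# Chow Groups and Unramified Witt Groups of Non-Split Flag Varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Karpenko has conjectured that, in any fixed codimension, the Chow group of a smooth projective quadric is torsion-free once the quadric is large enough. We prove this conjecture over every field of characteristic not two. In fact, the quadric of a form of dimension greater than $2^n$ has the motivic cohomology of the ambient projective space in all weights below $n$, and its unramified cohomology in degrees at most $n$ is that of the ground field. Both bounds are optimal. The results extend to varieties of isotropic flags, and they determine the untwisted and twisted unramified Witt groups of these varieties modulo a power of the fundamental ideal.

The proof rests on an instability property of the motivic Steenrod operations. Modulo the cohomology of the ground field, it bounds the number of Milnor operations that a class can survive in terms of its weight alone.

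**Contents**

- Introduction
- 1 Statement of the results
- 2 From quadrics to Čech schemes
- 3 Steenrod operations
- 4 Margolis homology
- 5 Translation

## Introduction

Let $q$ be a non-degenerate quadratic form over a field $F$ of characteristic not two, and let $X$ be a variety of flags of totally isotropic subspaces, for instance the projective quadric $Q$ of $q$.

When $q$ is split, $X$ is cellular, and its cohomology is a matter of combinatorics. For the Witt groups of split flag varieties, Calmès and Fasel [CF12] gave a vanishing criterion, and Zibrowius [Zib13] refined it by comparing Witt groups with the Tate cohomology of K-groups. Further computations may be found in [HZ21] and [HMW24]. As Zibrowius points out, his comparison is tied to algebraically closed fields.

Here we consider the opposite situation, in which $F$ is arbitrary and $q$ may be anisotropic. Balmer's Witt groups of $Q$ have been related to those of the even Clifford algebra by Xie [Xie19]. Much less is known about the cohomology of the Witt sheaf, even in degree zero, and about the unramified cohomology and Chow groups that govern it. We ask:

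> In a fixed degree, does the cohomology of $X$ still depend on the arithmetic of $q$ when the dimension of $q$ is large?

Two instances of this question have a long history.

The first concerns Chow groups. The torsion subgroup of $\mathrm{CH}^4(Q)$ can be infinite [KM90]. On the other hand, Karpenko showed that $\mathrm{CH}^2(Q)$ is torsion-free for $\dim q>8$ and that $\mathrm{CH}^3(Q)$ is torsion-free for $\dim q>12$ [Kar90, Kar95]. His *stabilization conjecture* [Kar91] predicts such a bound in every codimension. Sechin and Semenov [SS21] obtained torsion-freeness in low codimensions for forms in a high power of the fundamental ideal. For general forms, the conjecture has to our knowledge remained open in every codimension $i\ge5$.

**Theorem.** *If $\dim q>2^{i+1}$, then $\mathrm{CH}^i(Q)$ is infinite cyclic, generated by the $i$-th power of the hyperplane class.*

The second instance concerns the restriction map
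$$H^n(F,\mathbb Z/2)\to H^n_{\mathrm{nr}}(F(Q)/F,\mathbb Z/2).$$
Orlov, Vishik and Voevodsky [OVV07] proved that it is injective for $\dim q>2^n$. Its cokernel was studied in degrees $n\le4$ by Kahn, Rost and Sujatha [KRS98, KS00] and by Izhboldin [Izh01], and was found to vanish for large $q$. We know of no corresponding result in higher degrees.

**Theorem.** *If $\dim q>2^n$, this restriction map is bijective. Moreover, the unramified Witt group of $Q$ agrees with $\mathrm W(F)$ modulo the $(n+1)$-st power of the fundamental ideal.*

We derive both theorems from a single connectivity result, which also yields a Lefschetz theorem for the motivic cohomology of orthogonal flag varieties, and a similar theorem for hermitian forms over central simple algebras.

Our starting point is Voevodsky's theorem that the reduced cohomology of the Čech scheme of a large quadric is acyclic for the Milnor operations $Q_0,\dots,Q_n$ [Voe03b]. This implies that a non-zero class of minimal weight survives all these operations. The usual way to obtain a contradiction is to steer the class into a group known to vanish for geometric reasons, as in [Voe03b, KS00]. For a general quadric, few such groups are available. We use instead a fact that holds for every motivic space.

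**Theorem.** *If $y$ is a mod two motivic cohomology class of weight less than $n$, then $Q_n\cdots Q_1Q_0\,y$ is a sum of multiples of classes of positive weight coming from the ground field.*

This is deduced from the comparison between motivic and simplicial Steenrod operations, which is due to Brosnan and Joshua [BJ15] and to Guillou and Weibel [GW19]. We prove the case we need, using the structure of motivic Eilenberg–MacLane spaces [Voe10, HKØ17]. The general idea that unstable operations permit descent from the function field of a large quadric goes back to Vishik [Vis07], who applied it to cycles modulo those that vanish over an algebraic closure.

Vishik's method has an advantage over ours: its bounds are linear in the codimension. Our bounds are exponential. They are optimal for motivic and for unramified cohomology, but for Chow groups alone they are not optimal in general, as Karpenko's result in codimension three shows.

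## 1 Statement of the results

All fields have characteristic not two, all schemes are quasi-projective over a field, and $n\ge1$ is an integer. For a smooth scheme $Y$ we write $H^{p,w}(Y,A)$ for motivic cohomology in degree $p$ and weight $w$. By [Voe02], the integral groups are the higher Chow groups $\mathrm{CH}^w(Y,2w-p)$. In particular, $H^{2i,i}(Y,\mathbb Z)=\mathrm{CH}^i(Y)$, and all groups of negative weight vanish.

### 1.1 A Lefschetz theorem

Let $q$ be a non-degenerate quadratic form on an $F$-vector space $V$, and fix integers $0<j_1<\dots<j_k=j$. Let $\mathrm{Fl}$ be the variety of flags $E_1\subset\dots\subset E_k\subset V$ with $\dim E_i=j_i$, and let
$$X\subset\mathrm{Fl}$$
be the subvariety of totally isotropic flags. For $j=1$, this is the quadric $Q\subset\mathbb P(V)$. Our basic hypothesis is
$$\dim q>2^n+2(j-1).\tag{$*$}$$

**1.1 Lefschetz Theorem.** *If $(*)$ holds, the restriction map*
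$$H^{p,w}(\mathrm{Fl},\mathbb Z)\to H^{p,w}(X,\mathbb Z)$$
*is an isomorphism for all $p$ and all $w<n$.*

The groups on the left are explicit: they form a free module over the motivic cohomology of $F$, with the Schubert classes as a basis. The theorem also holds with finite coefficients, by the Five Lemma.

**1.2 Corollary.** *Suppose $\dim q>2^{i+1}$.*

*(a) The group $\mathrm{CH}^i(Q)$ is free of rank one on the $i$-th power of the hyperplane class.*

*(b) For every smooth $F$-scheme $Y$, the map $\mathrm{CH}^i(Y)\to\mathrm{CH}^i(Y_{F(Q)})$ is surjective.*

### 1.2 Unramified cohomology and Witt groups

**1.3 Theorem.** *If $(*)$ holds, the restriction map*
$$H^m(F,\mu_{2^s}^{\otimes(m-1)})\to H^m_{\mathrm{nr}}(F(X)/F,\mu_{2^s}^{\otimes(m-1)})$$
*is an isomorphism for all $m\le n$ and all $s\ge1$.*

Given a line bundle $\mathcal L$, let $\mathbf W(\mathcal L)$ denote the sheaf of Witt groups of $\mathcal L$-valued forms, and let $\mathbf I^m(\mathcal L)$ denote its filtration by powers of the fundamental ideal. We put
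$$\mathrm W_{\mathrm{nr}}(X,\mathcal L):=H^0(X,\mathbf W(\mathcal L)),\qquad I^m_{\mathrm{nr}}(X,\mathcal L):=H^0(X,\mathbf I^m(\mathcal L)),$$
and omit $\mathcal L$ when it is trivial. Thus $\mathrm W_{\mathrm{nr}}(X)$ is the unramified Witt group of $F(X)/F$.

**1.4 Theorem.** *Suppose $(*)$ holds, and let $\mathcal L$ be a line bundle over $\mathrm{Fl}$.*

*(a) The map $\mathrm W(F)/I^{n+1}(F)\to\mathrm W_{\mathrm{nr}}(X)/I^{n+1}_{\mathrm{nr}}(X)$ is an isomorphism.*

*(b) For all $p$, restriction is an isomorphism*
$$H^p\big(\mathrm{Fl},\mathbf W(\mathcal L)/\mathbf I^n(\mathcal L)\big)\xrightarrow{\ \cong\ }H^p\big(X,\mathbf W(\mathcal L)/\mathbf I^n(\mathcal L)\big).$$

*(c) If $\dim q>2^n+2j$ and $\mathcal L$ is not a square in $\operatorname{Pic}(\mathrm{Fl})$, then*
$$\mathrm W_{\mathrm{nr}}(X,\mathcal L)=I^{n+1}_{\mathrm{nr}}(X,\mathcal L).$$

Part (c) is a non-split counterpart, in degree zero, of the vanishing results for twisted Witt groups in [CF12, Zib13].

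*1.5 Remark.* The bound $2^n$ cannot be lowered. Let $q$ be an anisotropic $n$-fold Pfister form with $n\ge3$. Its symbol in $H^n(F,\mathbb Z/2)$ is non-zero and vanishes over $F(Q)$, so the conclusion of Theorem 1.3 fails. For the same reason, the symbol lifts to a class in $H^{n,n-1}(Q,\mathbb Z/2)$. This class does not come from $\mathbb P(V)$, because $Q$ and $\mathbb P(V)$ have the same étale cohomology in degree $n$ and the symbol does not vanish over $F(\mathbb P(V))$. So the conclusion of Theorem 1.1 fails too.

### 1.3 Hermitian forms

Let $A$ be a central simple algebra over $F$ or over a quadratic field extension of $F$, equipped with an involution whose fixed field in the centre is $F$. Let $h$ be a non-degenerate hermitian or skew-hermitian form on a finitely generated right $A$-module $V$. Let $\mathrm{Fl}_A$ be the $F$-variety of flags of submodules of $V$ of reduced dimensions $j_1<\dots<j_k=j$, and let $X_h\subset\mathrm{Fl}_A$ be the subvariety of totally isotropic flags.

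**1.6 Theorem.** *There is a constant $c$, depending only on $n$, $j$ and $\deg A$, such that*
$$H^{p,w}(\mathrm{Fl}_A,\mathbb Z)\to H^{p,w}(X_h,\mathbb Z)$$
*is an isomorphism for all $p$ and all $w<n$ whenever $\dim_FV>c$.*

In this range, the motivic cohomology of an orthogonal, symplectic or unitary flag variety therefore depends on the algebra but not on the form.

## 2 From quadrics to Čech schemes

In this section we isolate the statement on which all our results depend, Theorem 2.3, and derive its first geometric consequences.

### 2.1 Acyclic varieties

**2.1 Definition.** A morphism of smooth $F$-schemes, or of smooth simplicial $F$-schemes, is an **$n$-equivalence** if, after any extension of the ground field, it induces isomorphisms on $H^{p,w}(-,\mathbb Z)$ for all $p$ and all $w<n$. We call $Z$ **$n$-acyclic** if $Z\to\operatorname{Spec}F$ is an $n$-equivalence.

**2.2 Lemma.**

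*(a) An open immersion of smooth schemes whose complement has codimension at least $n$ is an $n$-equivalence.*

*(b) Let $Z\to Y$ be a smooth morphism of smooth schemes, of constant relative dimension. If the fibre $Z_y$ is $n$-acyclic over the residue field $F(y)$ for every point $y\in Y$, then $Z\to Y$ is an $n$-equivalence.*

*Proof.* Part (a) follows from the localization sequence for higher Chow groups [Blo94], since the complement contributes cycles of negative codimension only.

For (b), filter the cycle complex of $Z$ by the codimension of the image in $Y$. Localization gives a finite spectral sequence converging to $H^{*,w}(Z,\mathbb Z)$ whose $s$-th column is
$$\bigoplus_{y\in Y^{(s)}}H^{*-2s,\,w-s}(Z_y,\mathbb Z).$$
Flat pullback maps the coniveau spectral sequence of $Y$ to this one. For $w<n$, the map is an isomorphism on each column. ∎

### 2.2 Quadratic cones

The Čech scheme $\check C(Y)$ of a smooth scheme $Y$ is the simplicial scheme with $Y^{s+1}$ in degree $s$. If there is a morphism $Z\to Y$, the projection $Z\times\check C(Y)\to Z$ is a simplicial weak equivalence [Voe03b, Appendix B].

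**2.3 Connectivity Theorem.** *If $\dim q>2^n$, then $\check C(Q)$ is $n$-acyclic.*

The proof occupies Sections 3 and 4, which are independent of the rest of this section. Let
$$C(q):=\{v\in V\mid v\ne0,\ q(v)=0\}$$
be the punctured affine cone over $Q$.

**2.4 Proposition.** *If $\dim q>2^n$, then $C(q)$ is $n$-acyclic.*

*Proof.* We use induction on $n$, over all fields at once. For $n=1$, the claim says that $C(q)$ is geometrically connected, which holds as $\dim q\ge3$. So let $n\ge2$.

Suppose first that $q$ is isotropic, and write $q=xy+q_1(z)$. The subset $\{x=0,\ z=0\}$ of $C(q)$ has codimension $\dim q-2\ge n$. By Lemma 2.2(a), we may replace $C(q)$ by the complement $C^\circ$ of this subset. The morphism $x\colon C^\circ\to\mathbb A^1$ is smooth. Over $\mathbb G_m$ it is a trivial vector bundle, and its fibre over $0$ is $\mathbb A^1\times C(q_1)$. Since
$$\dim q_1>2^n-2\ge2^{n-1},$$
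this fibre is $(n-1)$-acyclic. Now compare the localization sequences of $\{0\}\subset\mathbb A^1$ and of $x^{-1}(0)\subset C^\circ$. In weight $w$, the closed parts contribute in weight $w-1$. The Five Lemma therefore shows that $C^\circ\to\mathbb A^1$ is an $n$-equivalence.

Now let $q$ be arbitrary, and consider the projections
$$C(q)\longleftarrow C(q)\times\check C(Q)\longrightarrow\check C(Q).$$
The left one is a weak equivalence. The form $q$ is isotropic over the residue field of every point of $Q^{s+1}$. So, by the isotropic case and Lemma 2.2(b), the right one is an $n$-equivalence in each simplicial degree, and hence an $n$-equivalence. We conclude by Theorem 2.3. ∎

**2.5 Corollary.** *Let $Z$ be a smooth $F$-scheme, and let $q$ be a possibly degenerate quadratic form in more than $2^n$ variables. If $Z_K$ is $n$-acyclic for every extension $K/F$ over which $q$ has a non-trivial zero, then $Z$ is $n$-acyclic.*

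*Proof.* If $q$ is degenerate, take $K=F$. Otherwise, both projections from $Z\times C(q)$ are $n$-equivalences by Lemma 2.2(b), and $C(q)$ is $n$-acyclic. ∎

## 3 Steenrod operations

Throughout this section, $F$ is perfect and cohomology has coefficients in $\mathbb Z/2$. A *space* is a pointed simplicial presheaf on smooth $F$-schemes. Its reduced motivic cohomology $\tilde H^{**}$ is a module over $H^{**}(F)$. We write
$$\mathfrak m:=\bigoplus_{w>0}H^{*,w}(F)$$
for the ideal of classes of positive weight, so that $H^{**}(F)/\mathfrak m=H^{0,0}(F)=\mathbb Z/2$. Over an algebraic closure $\bar F$ we have $H^{**}(\bar F)=\mathbb Z/2[\tau]$, with $\tau\in H^{0,1}$.

### 3.1 Recollections

We need the following facts from [Voe03a, §§9, 11, 13].

**(S1)** There are stable operations $\beta=\mathrm{Sq}^1$ and $P^i=\mathrm{Sq}^{2i}$, of bidegrees $(1,0)$ and $(2i,i)$. One sets $\mathrm{Sq}^{2i+1}=\beta P^i$. The Bockstein $\beta$ is a derivation. Over $\bar F$, the operations are $\tau$-linear, and their Cartan formula becomes the topological one on setting $\tau=1$. For $y\in\tilde H^{a,b}$, one has $P^iy=0$ if $i>a-b$ and $i\ge b$.

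**(S2)** The motivic Steenrod algebra is spanned, as a left $H^{**}(F)$-module, by the admissible monomials
$$\beta^{\epsilon_0}P^{s_1}\beta^{\epsilon_1}\cdots P^{s_l}\beta^{\epsilon_l},\qquad\epsilon_i\in\{0,1\},\quad s_i\ge1,\quad s_i\ge2s_{i+1}+\epsilon_i.$$
Here $s_{l+1}:=0$.

**(S3)** This algebra contains the Milnor operations $Q_m$, of bidegree $(2^{m+1}-1,2^m-1)$, with $Q_0=\beta$. If $Q_ix=0$ for all $i<m$, then $Q_m(xy)=Q_m(x)\,y+x\,Q_m(y)$.

We also use the Beilinson–Lichtenbaum theorem [Voe03b, §6]. Let $\varepsilon$ be the morphism from the étale to the Nisnevich site, and let $t_{\le w}$ denote truncation. The theorem says that
$$\mathbb Z/2^s(w)\simeq t_{\le w}R\varepsilon_*\mu_{2^s}^{\otimes w}.\tag{1}$$
In particular, $\tilde H^{p,w}$ agrees with étale cohomology for $p\le w$, and it vanishes for $p<0$.

### 3.2 Eilenberg–MacLane spaces

Fix $b\ge0$ and $a\ge\max(2b,1)$. Let $\mathcal K$ be the space associated with the complex $\mathbb Z/2(b)[a]$. It represents $\tilde H^{a,b}$, and we write $\iota$ for its fundamental class.

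**3.1 Theorem** (Voevodsky [Voe10, §3] in characteristic zero; Hoyois, Kelly and Østvær [HKØ17, §3] in general). *The reduced motive of $\mathcal K$ with coefficients in $\mathbb Z/2$ is a direct sum of Tate motives $\mathbb Z/2(w_\lambda)[p_\lambda]$ with $p_\lambda\ge2w_\lambda\ge0$.*

Thus there are classes $e_\lambda\in\tilde H^{p_\lambda,w_\lambda}(\mathcal K)$ such that
$$\tilde H^{p,w}(\mathcal K)=\prod_\lambda H^{p-p_\lambda,\,w-w_\lambda}(F)\cdot e_\lambda.\tag{2}$$
The formation of $\mathcal K$ commutes with base change to $\bar F$, so the same classes give such a decomposition over $\bar F$.

**3.2 Lemma.** *Over $\bar F$, the motivic cohomology of $\mathcal K$ injects into its étale cohomology in each weight. The latter is the cohomology of the topological Eilenberg–MacLane space $K(\mathbb Z/2,a)$. Consequently, the products in (2) have only finitely many non-zero factors.*

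*Proof.* By (2), multiplication by $\tau$ is injective on $\tilde H^{**}(\mathcal K_{\bar F})$. By (1), the group $\tilde H^{p,w}$ agrees with étale cohomology once $w\ge p$. This proves the first claim.

View $S:=K(\mathbb Z/2,a)$ as a constant simplicial presheaf. The morphism $\tau^b\colon\mathbb Z/2[a]\to\mathbb Z/2(b)[a]$ is a quasi-isomorphism in the étale topology. So the induced map $S\to\mathcal K$ is an étale-local weak equivalence, which proves the second claim.

Each group $\tilde H^p(S,\mathbb Z/2)$ is finite, so each integer $p$ occurs only finitely often among the $p_\lambda$. Only indices with $0\le p_\lambda\le p$ contribute to (2). ∎

The next lemma is a special case of the comparison studied in [BJ15, GW19].

**3.3 Lemma.** *Over $\bar F$, the class $P^i\iota$ is divisible by $\tau$ for every $i>b$.*

*Proof.* We first identify the étale realization of $P^i\iota$. For a pointed simplicial set $S$, viewed as a constant presheaf over $\bar F$, we have
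$$\tilde H^{**}(S)=\tilde H^*(S,\mathbb Z/2)[\tau].$$
On setting $\tau=1$, the motivic operation $\mathrm{Sq}^k$ thus induces a stable topological operation $\theta^k$ of degree $k$. By (S1), the $\theta^k$ satisfy the Cartan formula.

Let $t$ be a class of degree one. Then $\theta^1t=t^2$. The operation $\theta^2$ is a multiple of the topological $\mathrm{Sq}^2$, so $\theta^2t=0$ and $\theta^3t=\theta^1\theta^2t=0$. For $k\ge4$, we have $\theta^kt=0$ by (S1). Stable operations are determined by their values on products of classes of degree one, so $\theta^k$ is the topological $\mathrm{Sq}^k$. Taking $S=K(\mathbb Z/2,a)$ and using Lemma 3.2, we see that the étale realization of $P^i\iota$ is the étale Steenrod square $\mathrm{Sq}^{2i}_{\text{ét}}\iota$.

Next, we show that $\mathrm{Sq}^k_{\text{ét}}\iota$ is the realization of a motivic class of weight $2b$, for every $k$. For $k>a$ it is zero. For $k\le a$, consider the $E_\infty$-algebra $\mathcal A:=R\varepsilon_*\mathbb Z/2$ in complexes of Nisnevich sheaves of $\mathbb Z/2$-vector spaces. Let $N$ be the reduced chain complex of $\mathcal K$. By Steenrod's construction, $\mathrm{Sq}^k_{\text{ét}}\iota$ is the composition
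$$N[a-k]\longrightarrow(N\otimes N)_{h\Sigma_2}\xrightarrow{\ \iota\otimes\iota\ }(\mathcal A\otimes\mathcal A)_{h\Sigma_2}[2a]\longrightarrow\mathcal A[2a].$$
The first arrow is given by the diagonal and the generator of $H_{a-k}(B\Sigma_2,\mathbb Z/2)$, and the last by multiplication.

The class $\iota$ factors through $(t_{\le b}\mathcal A)[a]$. The cohomology sheaves of
$$(t_{\le b}\mathcal A\otimes t_{\le b}\mathcal A)_{h\Sigma_2}$$
vanish in degrees above $2b$, so the map from this complex to $\mathcal A$ factors through $t_{\le2b}\mathcal A=\mathbb Z/2(2b)$. This gives the required lift.

Let $z\in\tilde H^{a+2i,2b}(\mathcal K)$ be such a lift for $k=2i$. The classes $P^i\iota$ and $\tau^{i-b}z$ have the same bidegree and the same étale realization. By Lemma 3.2, they are equal. ∎

### 3.3 Instability modulo coefficients

The vanishing criterion in (S1) involves the degree of a class, and this makes it too weak for our purposes. Modulo $\mathfrak m$, the condition on the degree can be dropped.

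**3.4 Proposition.** *Let $\mathcal Y$ be a space, and let $y\in\tilde H^{a,b}(\mathcal Y)$, with $a$ arbitrary. Then*
$$P^iy\in\mathfrak m\cdot\tilde H^{**}(\mathcal Y)\qquad\text{for all }i>b.$$

*Proof.* The simplicial suspension isomorphism is $H^{**}(F)$-linear, preserves weights and commutes with $P^i$. So we may assume $a\ge\max(2b,1)$, and by naturality we may take $\mathcal Y=\mathcal K$ and $y=\iota$.

By Lemma 3.2, we can write $P^i\iota$ as a finite sum $\sum c_\lambda e_\lambda$ with homogeneous coefficients $c_\lambda\in H^{**}(F)$. By Lemma 3.3, each $c_\lambda$ becomes divisible by $\tau$ over $\bar F$. The coefficients of weight zero therefore vanish over $\bar F$. As $H^{*,0}(F)=H^{*,0}(\bar F)$, they vanish over $F$. ∎

**3.5 Theorem.** *Let $\mathcal Y$ be a space, and let $y\in\tilde H^{*,w}(\mathcal Y)$ with $w<n$. Then*
$$Q_n\cdots Q_1Q_0\,y\in\mathfrak m\cdot\tilde H^{**}(\mathcal Y).$$

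*Proof.* The operation $Q_n\cdots Q_0$ has bidegree $(2u+n+1,u)$ for some $u$. Expand it in admissible monomials as in (S2). We may ignore the terms whose coefficients lie in $\mathfrak m$. Every remaining monomial
$$\beta^{\epsilon_0}P^{s_1}\beta^{\epsilon_1}\cdots P^{s_l}\beta^{\epsilon_l}$$
has bidegree $(2u+n+1,u)$, so it contains exactly $n+1$ Bocksteins. In particular, $l\ge1$, and admissibility gives
$$s_1-(s_2+\dots+s_l)=\sum_{i=1}^l(s_i-2s_{i+1})\ \ge\ \sum_{i=1}^l\epsilon_i\ \ge\ n\ >\ w.$$
The class $y':=\beta^{\epsilon_1}P^{s_2}\cdots\beta^{\epsilon_l}y$ thus has weight $w+s_2+\dots+s_l<s_1$. By Proposition 3.4, $P^{s_1}y'$ lies in $\mathfrak m\cdot\tilde H^{**}(\mathcal Y)$. This submodule is preserved by $\beta$, since $\beta$ is a derivation of weight zero. ∎

## 4 Margolis homology

We now prove Theorem 2.3. Suppose $\dim q>2^n$, and let $\tilde{\mathcal X}$ be the cone of $\check C(Q)_+\to(\operatorname{Spec}F)_+$. Since the hypothesis is stable under field extensions, it suffices to show that
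$$\tilde H^{*,w}(\tilde{\mathcal X},\mathbb Z)=0\qquad\text{for }w<n.\tag{3}$$

The quadric has a point over an extension of degree at most two. By a transfer argument, the groups $\tilde H^{**}(\tilde{\mathcal X},\mathbb Z)$ are therefore killed by two [Voe03b, Appendix B]. So (3) is equivalent to the corresponding statement with coefficients in $\mathbb Z/2$. Mod two motivic cohomology is unchanged by purely inseparable extensions of the ground field, so we may assume that $F$ is perfect. We write
$$M:=\tilde H^{**}(\tilde{\mathcal X},\mathbb Z/2).$$

### 4.1 Contracting homotopies

Voevodsky shows that $M$ is acyclic with respect to $Q_m$ by constructing a contracting homotopy [Voe03b, proof of Theorem 3.2]. We need two further properties of this homotopy, both of which are visible from its construction.

**4.1 Lemma.** *For each $m$ with $1\le m\le n$, there is an $H^{**}(F)$-linear endomorphism $r_m$ of $M$, lowering weights by $2^m-1$, such that*
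$$Q_mr_m+r_mQ_m=\mathrm{id}\qquad\text{and}\qquad Q_ir_m=r_mQ_i\ \text{ for }i<m.$$

*Proof.* Put $d:=2^m-1$. As $\dim q>2^n$, there is a smooth subquadric $Q'\subset Q$ of dimension $d$. Its characteristic number
$$s_d(Q')=2(d+2-2^d)$$
is not divisible by four.

By [Voe03b, Theorem 2.11], there are a vector bundle $\mathcal N$ over $Q'$, of some rank $e$ and stably inverse to the tangent bundle, and a map $T^{e+d}\to\mathrm{Th}(\mathcal N)$ that induces the degree on top cohomology. Here $T$ is the Tate sphere. Form the cofibre sequence
$$T^{e+d}\to\mathrm{Th}(\mathcal N)\to\Gamma\xrightarrow{\ \partial\ }S^1\wedge T^{e+d}.$$
The Thom class lifts uniquely to a class $\alpha\in\tilde H^{2e,e}(\Gamma)$. Let $\sigma$ be the tautological class of $S^1\wedge T^{e+d}$. The following two facts are established in [Voe03b, §3].

- The map $\partial\wedge\mathrm{id}\colon\Gamma\wedge\tilde{\mathcal X}\to S^1\wedge T^{e+d}\wedge\tilde{\mathcal X}$ is a weak equivalence. This uses the morphism $Q'\to Q$.
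- We have $Q_m\alpha=\partial^*\sigma$. This uses the value of $s_d(Q')$.

Moreover, $Q_i\alpha=0$ for $i<m$. Indeed, $Q_i$ kills the Thom class, because $H^{2u+1,u}(Q')=0$ for all $u$. So $Q_i\alpha$ comes from a class on $S^1\wedge T^{e+d}$ of weight $e+2^i-1<e+d$, and every such class is zero.

Define $r_m$ by the equation
$$\partial^*\sigma\wedge r_m(x)=\alpha\wedge x.$$
This map is $H^{**}(F)$-linear and lowers weights by $d$. Applying $Q_i$ with $i\le m$ to both sides, and using stability and (S3), we obtain the stated identities. ∎

### 4.2 Proof of the Connectivity Theorem

Suppose that (3) fails, and let $w<n$ be the least weight in which there is a non-zero integral class $z$. Then $M$ vanishes in all weights below $w$.

The integral groups are killed by two. So $z$ is the integral Bockstein of a class $x\in M$ of weight $w$, and the reduction of $z$ modulo two is non-zero. In other words,
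$$Q_0x\ne0.$$

For $1\le m\le n$, the class $r_mx$ has weight less than $w$, so it vanishes. Lemma 4.1 gives
$$r_mQ_mQ_{m-1}\cdots Q_0x=Q_{m-1}\cdots Q_0x+Q_mQ_{m-1}\cdots Q_0\,r_mx=Q_{m-1}\cdots Q_0x.$$
Applying this for $m=n,n-1,\dots,1$, we find
$$r_1\cdots r_n\,(Q_n\cdots Q_0x)=Q_0x.$$

On the other hand, Theorem 3.5 allows us to write
$$Q_n\cdots Q_0x=\sum_\nu c_\nu y_\nu$$
with homogeneous elements $c_\nu\in\mathfrak m$ and $y_\nu\in M$, each product having the weight of the left-hand side. Since the $r_m$ are linear,
$$Q_0x=\sum_\nu c_\nu\cdot r_1\cdots r_n(y_\nu).$$
Each summand has weight $w$, and each $c_\nu$ has positive weight. So the classes $r_1\cdots r_n(y_\nu)$ have weight less than $w$, and they vanish. Hence $Q_0x=0$, a contradiction. ∎

## 5 Translation

### 5.1 Motivic cohomology

Let $\mathrm{St}_j(q)$ be the variety of linearly independent $j$-tuples in $V$ that span a totally isotropic subspace.

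**5.1 Lemma.** *If $(*)$ holds, then $\mathrm{St}_j(q)$ is $n$-acyclic.*

*Proof.* For $0\le i<j$, the projection $\mathrm{St}_{i+1}(q)\to\mathrm{St}_i(q)$ is smooth. Its fibre over a tuple with span $E$ is isomorphic to $\mathbb A^i\times C(q_i)$, where $q_i$ is the form induced on $E^\perp/E$. We have $\dim q_i=\dim q-2i>2^n$. So the projection is an $n$-equivalence by Proposition 2.4 and Lemma 2.2(b). ∎

*Proof of Theorem 1.1.* Let $Z$ be the variety of triples $(E_\bullet,E'_\bullet,f)$ consisting of a flag $E_\bullet\in X$, a flag $E'_\bullet\in\mathrm{Fl}$ and an isomorphism $f\colon E_k\to E'_k$ that takes one flag to the other. It has smooth projections
$$X\xleftarrow{\ \pi\ }Z\xrightarrow{\ \pi'\ }\mathrm{Fl}.$$

The fibre of $\pi$ over $E_\bullet$ is the variety of injective linear maps $E_k\to V$. This is an open subset of an affine space with complement of codimension $\dim V-j+1\ge n$, so it is $n$-acyclic. The fibre of $\pi'$ over $E'_\bullet$ is the variety of injective linear maps $E'_k\to V$ with totally isotropic image. This is $\mathrm{St}_j(q)$, which is $n$-acyclic by Lemma 5.1. Hence $\pi$ and $\pi'$ are $n$-equivalences.

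The section $E_\bullet\mapsto(E_\bullet,E_\bullet,\mathrm{id})$ of $\pi$ is then an $n$-equivalence as well. Its composition with $\pi'$ is the inclusion $X\subset\mathrm{Fl}$. ∎

*Proof of Corollary 1.2.* Part (a) is the case $j=1$, $n=i+1$ and $(p,w)=(2i,i)$ of Theorem 1.1. For (b), consider the maps
$$\mathrm{CH}^i(Y)\to\mathrm{CH}^i(Y\times C(q))\to\mathrm{CH}^i(Y_{F(C(q))})\leftarrow\mathrm{CH}^i(Y_{F(Q)}).$$
The first is an isomorphism by Proposition 2.4 and Lemma 2.2(b). The second is surjective by localization. The third is an isomorphism because $F(C(q))$ is purely transcendental over $F(Q)$. ∎

### 5.2 Unramified cohomology and Witt groups

*Proof of Theorem 1.3.* The case $m=0$ is clear, so let $1\le m\le n$. The passage from Čech schemes to unramified cohomology follows [KS00].

Put $\mathcal X:=\check C(X)$. The natural map $\mathrm{St}_j(q)\to X$ has sections Zariski-locally, so $\check C(\mathrm{St}_j(q))\to\mathcal X$ is a local weak equivalence. All powers of $\mathrm{St}_j(q)$ are $n$-acyclic by Lemmas 5.1 and 2.2(b). Hence $\mathcal X$ is $n$-acyclic.

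Write $\mu:=\mu_{2^s}^{\otimes(m-1)}$ and $\mathcal H^m:=R^m\varepsilon_*\mu$. From (1) we obtain an exact sequence
$$H^{m,m-1}(\mathcal X,\mathbb Z/2^s)\to H^m_{\text{ét}}(\mathcal X,\mu)\to H^0(\mathcal X,\mathcal H^m)\to H^{m+1,m-1}(\mathcal X,\mathbb Z/2^s).$$
As $m-1<n$, the outer groups agree with those of the field $F$. These vanish, because their degrees exceed their weights. By étale descent, the second group is $H^m(F,\mu)$.

It remains to identify the third group with $H^0(X,\mathcal H^m)=H^m_{\mathrm{nr}}(F(X)/F,\mu)$. It is the equalizer of the two pullbacks
$$p_1^*,\,p_2^*\colon H^0(X,\mathcal H^m)\to H^0(X\times X,\mathcal H^m),$$
so we must show that these coincide. This can be checked on the generic fibre $X_K$ of $p_1$, where $K=F(X)$.

The diagonal gives $X_K$ a rational point. A projective homogeneous variety with a rational point is rational, so every unramified class on $X_K$ is constant, and is determined by its value at this point. For $\xi\in H^0(X,\mathcal H^m)$, both $p_1^*\xi$ and $p_2^*\xi$ take the value $\xi\in H^m(K,\mu)$ there. ∎

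*Proof of Theorem 1.4.* Now let $\mathcal H^m:=R^m\varepsilon_*\mathbb Z/2$. The Milnor conjecture, in its form for sheaves, gives natural isomorphisms [OVV07, Mor05]
$$\mathbf I^m(\mathcal L)/\mathbf I^{m+1}(\mathcal L)\cong\mathcal H^m.\tag{4}$$

(a) For $m\le n$, consider the maps
$$I^m(F)/I^{m+1}(F)\to I^m_{\mathrm{nr}}(X)/I^{m+1}_{\mathrm{nr}}(X)\to H^0(X,\mathcal H^m).$$
The second is injective by (4), and the composition is bijective by Theorem 1.3. So the first is bijective, and the claim follows by induction along the filtration.

(b) By (1), there are exact triangles
$$\mathbb Z/2(m-1)\to\mathbb Z/2(m)\to\mathcal H^m[-m].$$
Theorem 1.1 thus shows that $H^p(\mathrm{Fl},\mathcal H^m)\to H^p(X,\mathcal H^m)$ is an isomorphism for all $p$ and all $m<n$. Now apply (4) and the Five Lemma.

(c) Let $K$ be the function field of the variety of totally isotropic subspaces of dimension $j+1$. This variety satisfies $(*)$, so $H^m(F,\mathbb Z/2)\to H^m(K,\mathbb Z/2)$ is injective for $m\le n$.

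Choose a totally isotropic subspace $U\subset V_K$ of dimension $j+1$. The flags contained in $U$ form a split flag variety inside $X_K$, and $\operatorname{Pic}(\mathrm{Fl})$ restricts isomorphically to its Picard group. Since $\mathcal L$ is not a square, it has odd degree on one of the Schubert lines $\mathbb P^1_K\subset X_K$. For such a line,
$$H^0(\mathbb P^1_K,\mathbf W(\mathcal L))=0.$$
Indeed, a section is constant on $\mathbb A^1_K$, and its twisted residue at infinity is that constant.

Now let $\varphi\in I^m_{\mathrm{nr}}(X,\mathcal L)$ with $m\le n$. By Theorem 1.3, its image in $H^0(X,\mathcal H^m)$ is a constant class $\xi\in H^m(F,\mathbb Z/2)$. Restriction to the line shows that $\xi_K=0$. Hence $\xi=0$, and $\varphi\in I^{m+1}_{\mathrm{nr}}(X,\mathcal L)$. The claim follows by induction on $m$. ∎

### 5.3 Hermitian forms

Let $Y$ be a smooth scheme that we wish to prove $n$-acyclic. We say that *we may assume* a property of the ground field if it suffices to prove that $Y_K$ is $n$-acyclic for all extensions $K$ with that property. By Corollary 2.5, we may assume that a given quadratic form in more than $2^n$ variables has a non-trivial zero. This step can be repeated a bounded number of times, each time with a form defined over the new ground field.

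**5.2 Lemma.** *Define $d(0,s):=s$ and $d(r,s):=2^n+2\,d(r-1,s)$. Given $r$ quadratic forms in at least $d(r,s)$ variables, we may assume that they all vanish on a common subspace of dimension $s$.*

*Proof.* Suppose that the first form vanishes on a subspace $U$ of dimension less than $d(r-1,s)$. Then $U^\perp/U$ has dimension greater than $2^n$. We may assume that the induced form has a non-trivial zero, and thereby enlarge $U$. Starting from $U=0$, we reach $\dim U=d(r-1,s)$ after a bounded number of steps. Now apply induction on $r$ to the restrictions of the other forms to $U$. ∎

*Proof of Theorem 1.6.* Define $Z$, $\pi$ and $\pi'$ as in the proof of Theorem 1.1, using $A$-linear maps.

Let $E$ and $N$ be modules of reduced dimensions $j$ and $u\ge j$. Over an algebraic closure, $\operatorname{Hom}_A(E,N)$ is a space of $u\times j$ matrices, or a product of two such spaces. The non-injective maps therefore have codimension $u-j+1$. In particular, the fibres of $\pi$ are $n$-acyclic when $V$ is large.

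It remains to treat a fibre of $\pi'$. After replacing $F$ by the relevant residue field, it has the form
$$Y=\{g\in\operatorname{Hom}_A(E,V)\mid g\text{ is injective and }h(g\,\cdot,g\,\cdot)=0\},$$
where $E$ has reduced dimension $j$. The equation takes values in the space $\mathcal S$ of hermitian, respectively skew-hermitian, forms on $E$, and $\dim\mathcal S\le j^2$. Its differential is surjective at every injective $g$. So $\pi'$ is smooth, and $Y$ has pure codimension $\dim\mathcal S$ in $\operatorname{Hom}_A(E,V)$.

We claim that, for $V$ large, we may assume that $V$ contains a totally isotropic submodule $U$ of reduced dimension at least
$$u:=n+j+j^2.$$
If the centre of $A$ is split, this bound is meant for both components of $U$. In that case $h$ is a perfect pairing between the two components of $V$, and we can take the sum of a suitable submodule of one component and its annihilator in the other.

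If the centre is a field, let $U$ be any totally isotropic submodule of reduced dimension less than $u$. The equation $h(v,v)=0$ on $U^\perp/U$ is a system of at most $\dim_FA$ quadratic forms. By Lemma 5.2, we may assume that it has a non-trivial zero $v$, and replace $U$ by $U+vA$. After at most $u$ such steps, either $U$ is large enough or the centre has become split. This proves the claim.

Let $\Omega\subset\operatorname{Hom}_A(E,V/U)$ be the open subset of maps that remain injective modulo $U^\perp$, and let $Y^\circ\subset Y$ be its preimage. The complement of $\Omega$ has codimension at least $u-j+1$. The complement of $Y^\circ$ in $Y$ therefore has codimension at least
$$u-j+1-j^2>n.$$
By Lemma 2.2(a), it suffices to show that $Y^\circ\to\Omega$ is an affine bundle.

Given a point of $\Omega$, choose a lift $g\colon E\to V$. The other lifts are the maps $g+f$ with $f\colon E\to U$. Since $U$ is totally isotropic, the equation for $g+f$ reads
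$$h(g\,\cdot,f\,\cdot)+h(f\,\cdot,g\,\cdot)=-h(g\,\cdot,g\,\cdot).$$
The form $h$ pairs $V/U^\perp$ perfectly with $U$, and $g$ embeds $E$ as a direct summand of $V/U^\perp$. So every sesquilinear form on $E$ can be written as $h(g\,\cdot,f\,\cdot)$. As two is invertible, the left-hand side is a surjective linear function of $f$ with values in $\mathcal S$. Hence $Y^\circ\to\Omega$ is an affine bundle, and $Y$ is $n$-acyclic.

All lower bounds imposed on $\dim_FV$ depend only on $n$, $j$ and $\deg A$. We conclude as in the proof of Theorem 1.1. ∎
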